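\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}

\title{Non-averaging subsets of arbitrary sets and the optimality of Behrend's construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every set of $n$ integers has a non-averaging subset of size $\Omega(n^{1/5})$ and that some sets of $n$ integers have none larger than $n^{1/5+o(1)}$. This determines the exponent in a problem of Erd\H{o}s, which was known to lie between $1/6$ and $1/4$, and shows that intervals are far from extremal. More generally, we determine the exponent, both for intervals and for arbitrary sets, when only averages of at most $t=n^{\tau}$ elements are forbidden. In particular, for every fixed $0<\tau\le 1/4$, a version of Behrend's construction gives the largest subset of $\{1,\dots,n\}$ with no non-trivial solution to $x_1+\dots+x_t=ty$, up to a factor $n^{o(1)}$.
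\end{abstract}

\section{Introduction}

How large a non-averaging subset can be found inside every set of $n$ integers? Here a set is \emph{non-averaging} if none of its elements is the mean of two or more distinct other elements. Let $g(n)$ be the largest $m$ such that every set of $n$ integers has a non-averaging subset of size $m$. Answering a question of Erd\H{o}s, Abbott~\cite{Abb} proved in 1980 that $g(n)\ge n^{1/13-o(1)}$, and Alon and Ruzsa~\cite{AR} improved this to $\Omega(n^{1/6})$ in 1999.

An upper bound comes from the interval $[n]=\{1,\dots,n\}$. Estimating the size $h(n)$ of its largest non-averaging subset is the Erd\H{o}s--Straus problem~\cite{EStr}. Bosznay~\cite{Bosz} showed that $h(n)=\Omega(n^{1/4})$. The upper bound $n^{1/2+o(1)}$ of Erd\H{o}s and S\'ark\"ozy~\cite{ES} was lowered to $n^{\sqrt2-1+o(1)}$ by Conlon, Fox and Pham~\cite{CFP} and then to $n^{1/4+o(1)}$ by Pham and Zakharov~\cite{PZ}. Together, these results give
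\[
\Omega(n^{1/6})\le g(n)\le n^{1/4+o(1)}.
\]
We show that the truth lies strictly between these two exponents.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that $cn^{1/5}\le g(n)\le n^{1/5+o(1)}$.
\end{thm}

This is one case of a more general result, in which the number of terms in an average is a parameter. We describe that result first for intervals, where it is also new.

\subsection{Short averages and Behrend's construction}

Call a set \emph{$t$-non-averaging} if none of its elements is the mean of at least $2$ and at most $t$ distinct other elements, and let $h_t(n)$ be the size of the largest such subset of $[n]$. Thus $h_2(n)$ is the largest size of a set with no three-term arithmetic progression, while $h_n(n)=h(n)$. A short average can be padded with copies of its mean, so a set is $t$-non-averaging whenever the equation
\begin{equation}\label{eq:roth}
x_1+\dots+x_t=ty
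\end{equation}
has only the trivial solutions $x_1=\dots=x_t=y$ in it.

The basic way to build such sets is due to Behrend~\cite{Beh}: take lattice points in convex position and read their coordinates as digits. It is a long-standing question how close this comes to the truth. For fixed $t$, it gives sets of size
\begin{equation}\label{eq:behrend}
n\exp\left(-(2\sqrt2+o(1))\sqrt{\log t\log n}\right).
\end{equation}
Work of Schoen and Shkredov~\cite{SSh}, Schoen and Sisask~\cite{SSi} and Kelley and Meka~\cite{KM} gives upper bounds of the shape $n\exp(-(\log n)^c)$ with $c<1/2$. For $t=2$, Elsholtz, Hunter, Proske and Sauermann~\cite{EHPS} showed that the constant $2\sqrt2$ is not optimal. At the other extreme, the theorem of Pham and Zakharov says that convexity gives the right exponent when $t\ge n^{1/4}$. We prove that it gives the right exponent whenever $t$ is a power of $n$.

\begin{thm}\label{thm:interval}
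Fix $0<\tau\le 1/4$ and let $t=n^{\tau}$. Then $h_t(n)=n^{\alpha(\tau)+o(1)}$, where
\[
\alpha(\tau)=\max_{r\in\Z,\ r\ge2}\ \frac{r-1}{r+1}\,\bigl(1-(r-1)\tau\bigr).
\]
The same estimate holds for the largest subset of $[n]$ in which \eqref{eq:roth} has only trivial solutions.
\end{thm}

The integer $r$ is the dimension of the construction. The function $\alpha$ is piecewise linear, with infinitely many pieces: it equals $1/2-\tau$ on $[1/8,1/4]$, equals $3(1-3\tau)/5$ on $[1/13,1/8]$, and so on. The case $\tau=1/4$ recovers the Pham--Zakharov theorem. As $\tau\to0$, we have $\alpha(\tau)=1-2\sqrt{2\tau}+O(\tau)$, which is the exponent in \eqref{eq:behrend}. So Behrend's constant $2\sqrt2$ is asymptotically correct when $t$ is a small power of $n$. Our argument does not apply to fixed $t$, and the $o(1)$ terms that it gives are not explicit.

The proof follows the strategy of Pham and Zakharov~\cite{PZ}, which combines the structure theorem for subset sums from~\cite{CFP} with a density increment for sets in nearly convex position. Given a $t$-non-averaging set $A$, we proceed as follows:
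\begin{enumerate}
\item We choose a subset $B$ of $A$ and a generalized arithmetic progression containing $B$ so as to maximize a score, which compares $|B|$ with the best construction of that dimension or higher.
\item We use the structure theorem to lift most of $B$ to a set in $\Z^e$, for some $e$, all of whose points are nearly extreme. The score is designed so that the change of dimension costs only a constant factor.
\item We find a cap of small volume which contains many of the lifted points.
\item We show that this cap has a larger score, a contradiction.
\end{enumerate}

\subsection{Arbitrary sets}

Let $g_t(n)$ be the largest $m$ such that every set of $n$ integers has a $t$-non-averaging subset of size $m$. For fixed $t$, the method of Koml\'os, Sulyok and Szemer\'edi~\cite{KSS} shows that $g_t(n)$ and $h_t(n)$ have the same order. This is an instance of their general principle that, for linear problems, the interval is the worst set up to a constant factor. For long equations, the principle fails by a power of $n$.

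\begin{thm}\label{thm:arbitrary}
Fix $0<\tau\le 1/5$ and let $t=n^{\tau}$. Then $g_t(n)=n^{\alpha_*(\tau)+o(1)}$, where
\[
\alpha_*(\tau)=\max_{r\in\Z,\ r\ge2}\ \frac{r-1}{r+1}\,(1-r\tau).
\]
\end{thm}

Since $g(n)\le g_t(n)$ and $\alpha_*(1/5)=1/5$, this contains the upper bound in Theorem~\ref{thm:main}. Larger values of $\tau$ give nothing new: by monotonicity in $t$, the exponents in Theorems~\ref{thm:interval} and~\ref{thm:arbitrary} remain equal to $1/4$ and $1/5$ from then on.

The difference between $\alpha$ and $\alpha_*$ has a simple source. Any set of integers can be given $r$ coordinates by a random homomorphism to the $r$-dimensional torus, but each coordinate must be confined to an arc of length about $1/t$ to prevent sums from wrapping around. An interval has one coordinate for free, namely, position on the real line. To prove the upper bound in Theorem~\ref{thm:arbitrary}, we must find a set in which this coordinate is useless.

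We take a random Cantor set of very small dimension. Every large subset of it contains a thin cluster with many points far away on either side. These distant points can correct any imbalance in the real coordinate, so the cluster must be in nearly convex position even after that coordinate is projected away. The randomness ensures that all other coordinates come at their full price.

This construction uses more and more scales as the exponent approaches $1/5$. Our last result shows that this is unavoidable.

\begin{thm}\label{thm:poly}
For every $\beta\ge1$, there is $c>0$ such that every $n$-element subset of $[n^{\beta}]$ has a non-averaging subset of size at least $cn^{1/5+c}$.
\end{thm}

\subsection*{Notation}

Logarithms are natural, $x_+=\max(x,0)$, and we ignore rounding where it has no effect. We write $X\ll Y$ or $Y\gg X$ for $X=O(Y)$. Implied constants may depend on the parameters which are fixed in the statement being proved. The set of subset sums of $A$ is denoted by $\Sigma(A)$.

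\section{GAPs and subset sums}

In this section, we show that a $t$-non-averaging set has a lift in which every point is nearly extreme.

\subsection{Preliminaries}

A \emph{generalized arithmetic progression}, or \emph{GAP}, of dimension $d\ge1$ is a set $P=\{x+\sum_{i=1}^d n_iq_i: n_i\in\Z,\ 0\le n_i<w_i\}$, together with its base point $x$, differences $q_i$ and widths $w_i$. Its \emph{volume} is $\Vol(P)=\prod_i w_i$. We do not require the sums to be distinct.

By a \emph{body}, we mean a compact convex set $Q\subset\R^e$ with non-empty interior and $Q=-Q$. We put $\|f\|_Q=\max_Q|f|$ for a linear functional $f$. We write $\#S=|S\cap\Z^e|$, and we call $Q$ \emph{full} if its integer points span $\R^e$.

\begin{lem}\label{lem:lattice}
Fix $e$ and let $Q$ be a body in $\R^e$.
\begin{enumerate}
\item $\#Q\gg\vol(Q)$, and if $Q$ is full, then also $\#Q\ll\vol(Q)$.
\item $\#(\lambda Q\cap V)\ll\lambda^{\dim V}\#Q$ for every subspace $V$ and every $\lambda\ge1$.
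\item If the integer points of $Q$ span a subspace of dimension $e'\ge1$, then there is a GAP $\tilde P\subset\Z^e$ of dimension $e'$ and volume $O(\#Q)$ with $Q\cap\Z^e\subseteq\tilde P\subseteq O(1)Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Some translate of $Q/2$ contains at least $\vol(Q/2)$ integer points, and their differences lie in $Q$. If $Q$ is full, then $eQ$ contains a fundamental domain for $\Z^e$, so $\#Q\le\vol((e+1)Q)$. This proves the first claim. For the second, cover $\lambda Q\cap V$ by $O(\lambda^{\dim V})$ translates of $Q/2$, each of which has at most $\#Q$ integer points. The third is the discrete John theorem of Tao and Vu~\cite{TV}, applied in the subspace in question.
\end{proof}

Our main tool is the following result. It is \cite[Theorem 1.5]{CFP}, with the progression $P$ there replaced by $P-P$ and the constant $c$ decreased.

\begin{thm}[Conlon--Fox--Pham~\cite{CFP}]\label{thm:cfp}
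For $\beta>1$ and $0<\eta<1$, there is $c>0$ such that the following holds for large $k$. Let $A\subseteq[k^{\beta}]$ have size $k$ and let $k^{\eta}\le s\le ck/\log k$. Then there are sets $A'\subseteq\hat A\subseteq A$ with $|A'|\le s$ and $|A\setminus\hat A|\le c^{-1}s\log k$, a box $R=\prod_{i=1}^m[-L_i,L_i]$ with $m\le c^{-1}$ and each $L_i$ a positive integer, and a homomorphism $\chi:\Z^m\to\Z$ such that
\begin{enumerate}
\item $\hat A\subseteq\chi(R\cap\Z^m)$;
\item $\chi$ is injective on $csR\cap\Z^m$;
\item $\Sigma(A')$ contains a translate of $\chi(csR\cap\Z^m)$.
\end{enumerate}
\end{thm}

\subsection{Lifting a set with no short averages}

Pham and Zakharov~\cite{PZ} used Theorem~\ref{thm:cfp} to place a non-averaging set in nearly convex position. We need a version of this step which limits the number of terms in an average and measures by how much a point fails to be extreme.

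\begin{lem}\label{lem:lift}
Fix $d\ge1$, $\beta>1$ and $0<\eta<1$, and let $k$ be large. Let $B$ be a $t$-non-averaging set of $k$ integers contained in a GAP of dimension $d$ and volume $v\le k^{\beta}$. Let $u=\min(k,t)$ and $k^{\eta}\le s\le u^{1-\eta}$. Then there are an integer $1\le e=O(1)$, a full body $Q\subset\R^e$, a set $Y\subseteq Q\cap\Z^e$ with $Y-Y\subseteq Q$, a linear functional $\phi$ with integer coefficients and an element $x_0\in B$ with the following properties:
\begin{enumerate}
\item The map $y\mapsto x_0+\phi(y)$ is an injection from $Y$ to $B$ which misses $O(s\log k)$ elements, and $\|\phi\|_Q\le\diam(B)$.
\item $\#Q\ll v\,s^{-(e-d)_+}$.
\item For each $a\in Y$, there is a linear functional $f$ with $\|f\|_Q=1$ and
\[
\sum_{y\in Y}f(y-a)_+\le 2ks/u.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let the GAP have widths $w_i$ and differences $q_i$. Choosing a coefficient vector for each element of $B$ gives a set $\tilde B\subseteq\prod_i[0,w_i-1]$ in $\Z^d$. We add a coordinate to count the terms in a sum and then encode everything in $\Z$. Let $K=5kv$ and $\iota(x_1,\dots,x_{d+1})=\sum_i x_iK^{i-1}$. This map is injective on the integer points of $[-2kv,2kv]^{d+1}$, and $A=\iota(\tilde B\times\{1\})$ consists of $k$ positive integers of size $k^{O(1)}$. Apply Theorem~\ref{thm:cfp} to $A$.

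For some integer $x$ and every $p\in csR\cap\Z^m$, there is a sum $\sigma(p)\in[0,kv]^{d+1}$ of distinct elements of $\tilde B\times\{1\}$, all corresponding to elements of $A'$, with $\iota(\sigma(p))=x+\chi(p)$. By the injectivity of $\iota$, we have $\sigma(p_1)+\sigma(p_2)=\sigma(p_3)+\sigma(p_4)$ whenever $p_1+p_2=p_3+p_4$. As the domain is a box, it follows that $\sigma(p)=\sigma(0)+\psi(p)$ for a homomorphism $\psi:\Z^m\to\Z^{d+1}$ with $\iota\circ\psi=\chi$. In particular, $\psi$ is injective on $csR\cap\Z^m$, and it maps $R\cap\Z^m$ into $[-kv,kv]^{d+1}$. So each element of $\hat A$ has a preimage $p\in R$ under $\chi$, and $\psi(p)$ is the corresponding element of $\tilde B\times\{1\}$.

Fix one of these preimages, corresponding to $x_0\in B$, and subtract it from all of them. Call the resulting set $\hat Y$, let $Y'\subseteq\hat Y$ correspond to $A'$, and put $Y=\hat Y\setminus Y'$. Identify the integer points in the span of $\hat Y$ with $\Z^e$, and let $Q=\conv(\hat Y-\hat Y)\subseteq2R$. This is a full body. The last coordinate of $\psi$ vanishes on $\Z^e$, so we now regard $\psi$ as a map from $\Z^e$ to $\Z^d$. With $\phi=\sum_i q_i\psi_i$, the first property holds.

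Let $h\le s$ be the last coordinate of $\sigma(0)$. It is also the last coordinate of $\sigma(p)$ for every $p\in\Z^e\cap(cs/2)Q$. Hence there is a sum $z$ of $h$ elements of $Y'$ such that
\begin{equation}\label{eq:absorb}
\text{for every }p\in\Z^e\cap(cs/2)Q,\text{ some }S\subseteq Y'\text{ has }|S|=h\text{ and }\psi\Bigl(\sum_{y\in S}y\Bigr)=\psi(z+p).
\end{equation}
Since $\psi$ is injective on these points $p$, we have $h\ge1$. Moreover, each $\psi(p)$ is a sum of $h$ elements of $\tilde B-\tilde B$. So it lies in $s\prod_i[-w_i,w_i]$ and in the span of the image of $\psi$, which has dimension at most $\min(d,e)$. Lemma~\ref{lem:lattice} gives
\[
s^e\,\#Q\ll\#((cs/2)Q)\ll s^{\min(d,e)}v,
\]
which is the second property.

Suppose that the third property fails for $a\in Y$. The function $f\mapsto\sum_{y\in Y} f(y-a)_+$ is the support function of the zonotope $\sum_{y\in Y\setminus\{a\}}[0,1](y-a)$, so this zonotope contains $(2ks/u)Q$. Since $ha-z\in sQ$, we can write
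\[
ha-z=\sum_{y\in Y\setminus\{a\}}\lambda_y(y-a)
\]
with $0\le\lambda_y\le u/2k$. The coefficients sum to at most $u/2$. Consider the polytope of all coefficient vectors with entries in $[0,1]$ which give the same vector and have the same sum. At a vertex of this polytope, at most $e+1$ entries are fractional. Let $T$ be the set where the entries equal $1$. Then $|T|\le u/2$, and
\[
p=ha-z-\sum_{y\in T}(y-a)
\]
is an integer point of $(e+1)Q$. Taking $S$ as in \eqref{eq:absorb}, we get $\sum_{y\in S\cup T}\phi(y-a)=0$. Thus $x_0+\phi(a)$ is the mean of $|S\cup T|$ distinct other elements of $B$. This number is positive, cannot be $1$, and is at most $s+u/2\le t$, a contradiction.
\end{proof}

\section{Convex geometry}

We first show that a set of nearly extreme points is concentrated in a small cap. We then give the constructions which match this bound.

\subsection{Finding a dense cap}

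The next lemma plays the role of \cite[Lemma 1]{PZ}. The idea of following a point together with its normal vector comes from Dudley's work~\cite{Dud} on approximating convex sets.

\begin{lem}\label{lem:cap}
For each $r\ge1$, there is $c>0$ such that the following holds for $0<\theta<1$. Let $Q$ be a body in $\R^r$ and let $(x_y)_{y\in Y}$ be a finite family of points whose differences lie in $Q$. Suppose that for each $a\in Y$ there is a linear functional $f_a$ with $\|f_a\|_Q=1$ and
\[
\frac1{|Y|}\sum_{y\in Y}f_a(x_y-x_a)_+\le c\,\theta^{2r}.
\]
Then there are $Y^*\subseteq Y$ with $|Y^*|\gg\theta^{r-1}|Y|$ and a body $Q'\subseteq Q$ with $\vol(Q')\ll\theta^{r+1}\vol(Q)$ such that $x_y-x_{y'}\in Q'$ for all $y,y'\in Y^*$.
\end{lem}

\begin{proof}By John's theorem, we may assume that $Q$ lies between the balls of radii $1$ and $\sqrt r$ about the origin. Write $f_a=\mu_a\langle u_a,\cdot\rangle$, where $u_a$ is a unit vector and $\mu_a\ge r^{-1/2}$. Call $a,y\in Y$ \emph{compatible} if
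\[
\langle u_a,x_y-x_a\rangle\le\theta^2\qquad\text{and}\qquad\langle u_y,x_a-x_y\rangle\le\theta^2.
\]
By Markov's inequality, the proportion of incompatible pairs is at most $2\sqrt r\,c\,\theta^{2r-2}$.

Put $z_a=x_a+u_a$ and tile $\R^r$ by cubes of side $\theta$. Suppose that $T\subseteq Y$ is pairwise compatible and let $K=\conv\{x_a:a\in T\}$. For $a\in T$, the distance from $z_a$ to $K$ lies between $1-\theta^2$ and $1$. The set of points at distance $1+O(\theta)$ from the convex set $K$ has volume $O(\theta)$. Hence these points $z_a$ meet at most $M$ cubes, for some integer $M\ll\theta^{1-r}$ not depending on $T$. Choose $c$ so that the proportion of incompatible pairs is at most $1/(128M^2)$.

We claim that some cube contains $z_a$ for at least $|Y|/8M$ indices $a$. Indeed, pick $2M$ elements of $Y$ independently at random. With probability at least $1/2$, they are pairwise compatible, and then at least $M$ of them land in a cube that has already been visited. If the claim failed, the expected number of such repeats would be less than $M/2$, contradicting Markov's inequality.

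Let $Y_1$ be the set of indices in such a cube. At most half of the pairs in $Y_1$ are incompatible, so some $a\in Y_1$ is compatible with all elements of a set $Y^*\subseteq Y_1$ of size at least $|Y_1|/2$. For $y\in Y^*$, let $p=x_y-x_a$ and $w=u_y-u_a$. Then $|p+w|^2\le r\theta^2$ and $\langle p,w\rangle\ge-2\theta^2$, so $|p|,|w|\ll\theta$. Furthermore,
\[
\theta^2\ge\langle u_a,p\rangle=\langle u_y,p\rangle-\langle w,p\rangle\ge-O(\theta^2).
\]
We may therefore take $Q'=\{x\in Q:|x|\le C\theta,\ |\langle u_a,x\rangle|\le C\theta^2\}$ for a large constant $C$.
\end{proof}

\subsection{Constructions}

The first construction below is Behrend's, with a paraboloid in place of the sphere as in~\cite{Bosz}. The second combines random dilation, used for this problem by Alon and Ruzsa~\cite{AR}, with the form of Behrend's construction on a torus given by Green and Wolf~\cite{GW}.

\begin{prop}\label{prop:lower}
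Fix $r\ge2$ and let $t\ge2$ be an integer.
\begin{enumerate}
\item The interval $[n]$ has a subset of size $\Omega((n/t^{r-1})^{(r-1)/(r+1)})$ in which \eqref{eq:roth} has only trivial solutions.
\item Every set $X$ of $n$ integers has such a subset of size $\Omega((n/t^{r})^{(r-1)/(r+1)})$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first claim, consider the $q^{r-1}$ integers
\[
1+\sum_{i=1}^{r-1}z_i(tq)^{i-1}+|z|^2(tq)^{r-1},\qquad z\in\{0,\dots,q-1\}^{r-1},
\]
which lie in $[rt^{r-1}q^{r+1}]$. There are no carries, so a solution to \eqref{eq:roth} gives vectors with $\sum_j z^{(j)}=tz$ and $\sum_j|z^{(j)}|^2=t|z|^2$. Then $\sum_j|z^{(j)}-z|^2=0$. It remains to take $q$ as large as possible.

For the second claim, let $\theta=(t^r/n)^{1/(r+1)}$, which we may assume is less than $1$. Choose $\omega,\omega'\in\R^r/4t\Z^r$ independently and uniformly, and let $\xi(x)\in[-2t,2t)^r$ represent $x\omega+\omega'$. The points $\xi(x)$ with $x\in X$ are uniform and pairwise independent. Let
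\[
\mathcal S=\{\xi\in\R^r:1-\theta^2<|\xi|^2\le1\}.
\]
Suppose that $A\subseteq X$ is mapped into $\mathcal S$ and that distinct elements have images at distance at least $\theta$. For a solution to \eqref{eq:roth} in $A$, the vector $\sum_j\xi(x_j)-t\xi(y)$ lies in $4t\Z^r$ and has length at most $2t$, so it is zero. But for $x\in A\setminus\{y\}$,
\[
\langle\xi(x),\xi(y)\rangle\le\tfrac12\bigl(1+|\xi(y)|^2-\theta^2\bigr)<|\xi(y)|^2,
\]
so the solution is trivial.

Now take $\Omega(\theta^{1-r})$ unit vectors at mutual distance at least $3\theta$, and intersect $\mathcal S$ with the ball of radius $\theta$ about each. Each of these regions has volume $\Omega(\theta^{r+1})$, so it receives $\mu\gg n\theta^{r+1}t^{-r}=1$ points in expectation. By the second moment method, it is occupied with probability at least $\mu/(1+\mu)$. For some $\omega,\omega'$, a positive proportion of the regions are therefore occupied, and we form $A$ by taking one element for each.
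\end{proof}

Proposition~\ref{prop:lower} gives the lower bounds in Theorems~\ref{thm:interval} and~\ref{thm:arbitrary}. A $t$-non-averaging set with at most $t$ elements is non-averaging, so its second part, with $r=2$ and $t=\lceil n^{1/5}\rceil$, also gives the lower bound in Theorem~\ref{thm:main}. To do better for sets of polynomial diameter, we add the real coordinate at a well-chosen scale.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We may assume that $n$ is large. Let $X$ be the set, $K=\lceil n^{1/10}\rceil$, $H=\lceil10\beta\rceil$ and $I_0=[K^H]$. Given an interval $I_i$ containing $n_i\ge1$ elements of $X$, split it into $K$ equal intervals. By dyadic pigeonholing, there are $j_i\ge1$ of these, no two adjacent, each containing $\Omega(n_i/(j_i\log n))$ elements of $X$. Let $I_{i+1}$ be one of them and put $p_i=j_0\cdots j_{i-1}$. Then $n_i\ge n^{1-o(1)}/p_i$, and $n_H=1$.

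Let $\delta=(2/3)^H/2$. If $j_i^2\le n^{\delta}p_i$ for all $i<H$, then $p_{i+1}\le n^{\delta/2}p_i^{3/2}$, so $p_H\le n^{1/2}$, which is impossible. Hence, for some $i$, the interval $I_i$ contains $j=j_i$ non-adjacent subintervals, each with at least $n'$ elements of $X$, where $n'j^3\ge n^{1+\delta-o(1)}$.

Put $t=\lceil n^{1/5+\delta/6}\rceil$ and $\theta=j/t\le1/K$. Define $\xi(x)\in\R^3$ for $x\in X\cap I_i$ as follows. The first coordinate is given by an affine map from $I_i$ onto $[-1/2,1/2]$. The last two are chosen at random as in the previous proof, and $\mathcal S\subset\R^3$ is defined as there. Divide the circle of directions in the last two coordinates into $\Omega(1/\theta)$ arcs of length $\theta$, separated by gaps of length at least $3\theta$. For each $x$ and each arc, the probability that $\xi(x)$ lies in $\mathcal S$ with direction in that arc is $\Omega(\theta^3/t^2)$, and $n'\theta^3/t^2=n'j^3/t^5\ge1$. By the second moment method, we may choose one such element for each of $\Omega(j/\theta)=\Omega(t)$ pairs consisting of a subinterval and an arc. Their images are at mutual distance at least $\theta$, so they form a $t$-non-averaging set, as before. Any subset of it with at most $t$ elements is non-averaging.
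\end{proof}

\section{Proof of Theorem~\ref{thm:interval}}\label{sec:interval}

In this section and the next, we fix $0<\tau\le1/4$ and $0<\eps\le\min(\tau,10^{-4})$, and let $n$ be large. We put
\[
t=n^{\tau},\qquad\theta=n^{-\eps^5},\qquad s(k)=\min(k,t)^{1-\eps}.
\]
For integers $r\ge0$ and real $k\ge1$, define
\[
F_r(k)=\inf_{j\in\Z,\ j\ge\max(r,2)}s(k)^{j-r}k^{(j+1)/(j-1)}\qquad\text{and}\qquad G_r(k)=k^{-\eps}F_r(k).
\]
Roughly speaking, $F_r(k)$ is the volume that an $r$-dimensional box needs in order to hold a $t$-non-averaging set of size $k$. Indeed, $k$ points in convex position in $\Z^j$ fit in volume $k^{(j+1)/(j-1)}$, and each dimension that is encoded in digits costs a factor of about $s(k)$. Let $\rho_r=(r+1)/(r-1)$ for $r\ge2$ and $\rho_0=\rho_1=5$.

\begin{lem}\label{lem:F}
The following hold for $1\le k'\le k$:
\begin{enumerate}
\item $G_{r+1}(k)\le G_r(k)\le s(k)G_{r+1}(k)$.
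\item $G_r(k')\ge(k'/k)^{\rho_r-\eps}G_r(k)$. In particular, $G_r(k)\le k^{\rho_r-\eps}$.
\item If $G_r(k)\ge n^{\eps/2}k$, then $k\ge n^{\eps/8}$ and $r\le3/\eps$.
\item If $k\ge n^{\eps/8}$ and $1\le r\le3/\eps$, then $G_{r-1}(k)\ge n^{\eps^3/72}G_r(k)$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first claim, compare term $j$ of $F_r$ with terms $j+1$ and $j$ of $F_{r+1}$.

For the second, first let $r\ge2$. On $[1,t]$, the function $F_r$ is a fixed power of $k$, with exponent at most $\rho_r$ because of the term $j=r$. On $[t,\infty)$, it is an infimum of constant multiples of powers with exponents at most $\rho_r$. So $F_r(k)k^{-\rho_r}$ is non-increasing. For $r\le1$, use $F_r=s^{2-r}F_2$ and $s(k')/s(k)\ge k'/k$.

In the third claim, we have $k^{\rho_r-1-\eps}\ge n^{\eps/2}$, and it suffices to note that $\rho_r\le5$ and that $\rho_r>1+\eps$ forces $r\le3/\eps$.

Finally, $F_{r-1}=sF_r$ if $r\le2$, and $F_{r-1}=\min(k^{\rho_{r-1}},sF_r)$ if $r\ge3$. The last claim follows, since $s(k)\ge n^{\eps/16}$, $F_r\le k^{\rho_r}$ and, for $r\ge3$, $\rho_{r-1}-\rho_r\ge1/r^2\ge\eps^2/9$.
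\end{proof}

We will also use that, for $1\le r\le3/\eps$,
\begin{equation}\label{eq:gain}
\theta^{(r-1)(\rho_r-\eps)-(r+1)}\ge n^{\eps^6}\qquad\text{and}\qquad\theta^{5r}n^{\eps^3/72}\ge n^{\eps^3/100}.
\end{equation}
In the first inequality, the exponent of $\theta$ is $-2$ if $r=1$ and $-\eps(r-1)$ otherwise. In the second, $\theta^{5r}\ge n^{-15\eps^4}$.

\begin{prop}\label{prop:interval}
Let $A$ be a $t$-non-averaging subset of $[n]$. If a non-empty set $B\subseteq A$ is contained in a GAP $P$ of dimension $d$, then the \emph{score} $G_d(|B|)/\Vol(P)$ is at most $n^{\eps}$.
\end{prop}

\begin{proof}
Suppose not. Since $\Vol(P)\ge|B|$, Lemma~\ref{lem:F} shows that any pair with score greater than $n^{\eps}$ has $|B|\ge n^{\eps/8}$, $d\le3/\eps$ and $\Vol(P)\le|B|^5$. We may therefore choose $(B,P)$ with maximum score $\Phi>n^{\eps}$. Let $k=|B|$, and apply Lemma~\ref{lem:lift} with $s=s(k)$ and $\eta=\eps/20$ to obtain $e$, $Q$, $Y$ and $\phi$. By the second property there and Lemma~\ref{lem:F}(1),
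\[
G_e(k)/\#Q\gg\Phi.
\]
As $\#Q\ge|Y|\ge k/2$, Lemma~\ref{lem:F}(3) gives $e\le3/\eps$.

We have $s/\min(k,t)\le n^{-\eps^2/8}=o(\theta^{2e})$, so Lemma~\ref{lem:cap} applies to $Y$. It gives a set $Y^*$ of size $k'\gg\theta^{e-1}k$ whose differences lie in a body $Q'\subseteq Q$ with $\vol(Q')\ll\theta^{e+1}\vol(Q)$. Let $e'\ge1$ be the dimension of the span of the integer points of $Q'$. By Lemma~\ref{lem:lattice}(3), the subset of $B$ corresponding to $Y^*$ lies in a GAP of dimension $e'$ and volume $O(\#Q')$. Let $\Phi'$ be the score of this new pair.

If $e'=e$, then $Q'$ is full, so $\#Q'\ll\theta^{e+1}\#Q$ by Lemma~\ref{lem:lattice}(1). Lemma~\ref{lem:F}(2) and \eqref{eq:gain} give
\[
\Phi'\gg\theta^{(e-1)(\rho_e-\eps)-(e+1)}\Phi\ge n^{\eps^6}\Phi.
\]
If $e'<e$, we use only that $\#Q'\le\#Q$. Parts 1, 2 and 4 of Lemma~\ref{lem:F} give
\[
\Phi'\gg\theta^{5e}G_{e-1}(k)/\#Q\gg\theta^{5e}n^{\eps^3/72}\Phi\ge n^{\eps^3/100}\Phi.
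\]
Either way, this contradicts the maximality of $\Phi$.
\end{proof}

To turn a bound on $F_r$ into a bound on $k$, we note that, for $r\in\{0,1\}$,
\begin{equation}\label{eq:invert}
F_r(k)\le n^{1+3\eps}\quad\Longrightarrow\quad\frac{\log k}{\log n}\le\max\Bigl(\tau,\ \max_{j\ge2}\frac{j-1}{j+1}\bigl(1-(j-r)\tau\bigr)+5\eps\Bigr).
\end{equation}
Indeed, if $k\ge t$, then $t^{(1-\eps)(j-r)}k^{(j+1)/(j-1)}\le n^{1+3\eps}$ for some $j\ge2$. This forces $t^{j-r}\le n^2$, and so $t^{j-r}k^{(j+1)/(j-1)}\le n^{1+5\eps}$.

\begin{proof}[Proof of Theorem~\ref{thm:interval}]
Let $A\subseteq[n]$ be $t$-non-averaging. Proposition~\ref{prop:interval}, with $B=A$ and $P=[n]$, gives $F_1(|A|)\le n^{1+2\eps}$. Since $\tau\le(1-\tau)/3\le\alpha(\tau)$, it follows from \eqref{eq:invert} that $|A|\le n^{\alpha(\tau)+5\eps}$. As $\eps$ can be arbitrarily small, this matches Proposition~\ref{prop:lower}(1).
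\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:arbitrary}}

We keep the notation of Section~\ref{sec:interval}. Our aim is to construct a set $X$ in which a GAP of dimension $d$ is no more useful than a GAP of dimension $d-1$ was before.

\subsection{A random Cantor set}

Let
\[
D=\lceil\eps^{-7}\rceil,\qquad b=\lceil n^{1/D}\rceil,\qquad J=\lceil(\log n)^3\rceil,\qquad N_\ell=n^{2(D+1-\ell)}\quad(1\le\ell\le D+1).
\]
Then $b\le2n^{\eps^7}$ and $n\le b^D\le2n$. Consider the rooted tree of depth $D$ in which every vertex other than a leaf has $b$ children, numbered from $0$ to $b-1$. The root has level $0$. Each vertex of level $\ell\ge1$ and number $i$ receives an independent, uniformly random integer label from $[3iN_\ell,(3i+1)N_\ell)$. The \emph{position} of a vertex is the sum of the labels on the path to it from the root. Let $X$ be the set of positions of the leaves, and let $X_u$ be the set of positions of the leaves below a vertex $u$.

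If $u$ has level $\ell$ and position $p$, then $X_u\subseteq[p,p+4bN_{\ell+1})$. Consequently, the sets $X_u$ belonging to siblings of level $\ell$ lie in disjoint intervals, at distance more than $N_\ell$ from one another. In particular, $|X|=b^D$.

\begin{defn}
A non-empty set $B\subseteq X$ is \emph{spread of level $\ell$} if $B\subseteq X_{u_0}$ for a vertex $u_0$ of level $\ell-1$ and at least $J$ children $u$ of $u_0$ satisfy $|B\cap X_u|\ge|B|/2b$.
\end{defn}

Such a set has $N_\ell<\diam(B)<4bN_\ell$. If $B\subseteq X_{u_0}$ fails the condition at $u_0$, then some child $u$ has $|B\cap X_u|\ge|B|/2J$. By iterating, we see that
\begin{equation}\label{eq:spread}
\text{every }B\subseteq X\text{ with }|B|>(2J)^D\text{ has a spread subset of size at least }|B|/(2J)^D.
\end{equation}

Call a GAP of integers \emph{bounded} if its dimension is at most $\log n$ and its base point, differences and widths are at most $n^{\log n}$ in absolute value. A GAP can be tailored to capture unusually much of a few branches of the tree. The next lemma says that this cannot be done for $J$ branches at once.

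\begin{lem}\label{lem:host}
The labels can be chosen so that the following holds whenever $B\subseteq X$ is spread of level $\ell$ and $P$ is a bounded GAP containing all but at most $|B|/4b$ elements of $B$:
\begin{enumerate}
\item $|B|\le4b^3\cdot b^{D-\ell}|P|/N_\ell$.
\item For $\ell<\ell'\le D$ and $W=4bN_{\ell'}$, we have $|P+\{-W,\dots,0\}|\ge b^{\ell-\ell'-2}N_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a finite set $T\subset\Z$, a vertex $u_0$ of level $\ell-1$ and a level $\ell'\ge\ell$. Call a child $u$ of $u_0$ \emph{bad} if more than $b^{\ell'-\ell+2}|T|/N_\ell$ of the vertices of level $\ell'$ in its subtree have their positions in $T$. Condition on the position of $u_0$. There are $b^{\ell'-\ell}$ such vertices, and because of the label of $u$, each has its position in $T$ with probability at most $|T|/N_\ell$. By Markov's inequality, $u$ is bad with probability at most $b^{-2}$. Different children are independent, so the probability that at least $J$ of them are bad is at most
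\[
\binom bJb^{-2J}\le b^{-J}\le\exp(-(\log n)^4/D).
\]
There are $\exp(O((\log n)^3))$ bounded GAPs. By the union bound, we can choose the labels so that fewer than $J$ children are bad for every $u_0$, every $\ell'$ and every $T$ of the form $P$ or $P+\{-W,\dots,0\}$ as in the statement.

Given $B$ and $P$, there are at least $J$ children $u$ with $|B\cap P\cap X_u|\ge|B|/4b$. For each $T$ and $\ell'$, one of them is not bad. Taking $T=P$ and $\ell'=D$ gives the first claim. For the second, let $T=P+\{-W,\dots,0\}$. If a leaf has its position in $P$, then its ancestor of level $\ell'$ has its position in $T$. Hence $1\le b^{\ell'-\ell+2}|T|/N_\ell$.
\end{proof}

From now on, we fix such a choice of labels.

\subsection{Removing the real coordinate}

For a spread set $B$ of level $\ell$ contained in a bounded GAP $P$ of dimension $d$, we put
\[
E(B,P)=b^{D-\ell}\Vol(P)/N_\ell\qquad\text{and}\qquad\Phi(B,P)=G_{d-1}(|B|)/E(B,P).
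\]
The quantity $E(B,P)$ bounds the expected number of leaves in $P$ below a given vertex of level $\ell$. Note the index $d-1$ in the new score $\Phi$.

\begin{prop}\label{prop:tree}
If $A\subseteq X$ is $t$-non-averaging, then $\Phi(B,P)\le n^{\eps}$ for every such pair with $B\subseteq A$.
\end{prop}

\begin{proof}
Suppose not, and choose $(B,P)$ with maximum score $\Phi>n^{\eps}$. Let $B$ have size $k$ and level $\ell$, and let $P$ have dimension $d$. By Lemma~\ref{lem:host}(1), we have $E(B,P)\ge k/4b^3$. So Lemma~\ref{lem:F} gives $k\ge n^{\eps/8}$, $d-1\le3/\eps$ and $\Vol(P)\le k^5N_1=k^{O(1)}$.

\medskip
\noindent\textbf{Step 1: Lifting.} Apply Lemma~\ref{lem:lift} with $s=s(k)$ and $\eta=\eps/20$ to obtain $e$, $Q$, $Y$, $\phi$ and $x_0$. Put
\[
r=e-1,\qquad\gamma=s/\min(k,t),\qquad E_1=b^{D-\ell}\,\#Q/N_\ell,
\]
and note that $1/n\le\gamma\le n^{-\eps^2/8}$. By the second property in Lemma~\ref{lem:lift} and Lemma~\ref{lem:F}(1),
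\begin{equation}\label{eq:lifted}
G_r(k)/E_1\gg\Phi.
\end{equation}
Let $\tilde P$ be the GAP given by Lemma~\ref{lem:lattice}(3) for $Q$, and let $P_1=x_0+\phi(\tilde P)$. Since $\|\phi\|_Q$ and $\#Q$ are $n^{O(1)}$, this GAP is bounded. It contains the image of $Y$, which misses only $O(s\log k)=o(k/b)$ elements of $B$. Thus $k\ll b^3E_1$ by Lemma~\ref{lem:host}(1), and $r\le3/\eps$ by \eqref{eq:lifted} and Lemma~\ref{lem:F}(3).

\medskip
\noindent\textbf{Step 2: Projecting the middle cluster.} Since $B$ is spread, we can choose three siblings of level $\ell$, in increasing order, such that the sets $Y_-$, $Y_0$, $Y_+$ of points of $Y$ which map below them each have size at least $k/4b$. Let $L=\|\phi\|_Q$, so that $N_\ell<L<4bN_\ell$, and pick $\omega\in Q$ with $\phi(\omega)=L$. Put
\[
\pi(x)=x-\frac{\phi(x)}{L}\,\omega\qquad\text{and}\qquad Q_0=Q\cap\ker\phi.
\]
Then $\pi$ projects $\R^e$ onto the $r$-dimensional space $\ker\phi$, and $\pi(Q)\subseteq2Q_0$.

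Let $a\in Y_0$, let $f$ be the functional given for $a$ by Lemma~\ref{lem:lift}, and let $\mu=\max_{Q_0}|f|$. We claim that $\mu\gg1/b$. Choose the sign $\pm$ so that $\pm f(\omega)\ge0$. Since $\sum_{y\in Y}f(y-a)_+\le2\gamma k$, some $y\in Y_\pm$ has $f(y-a)\le8b\gamma$. On the other hand, $\pm\phi(y-a)>N_\ell>L/4b$, so
\[
f(y-a)=f(\pi(y-a))+\frac{\phi(y-a)}{L}f(\omega)\ge-2\mu+\frac{|f(\omega)|}{4b}.
\]
Therefore,
\[
1=\|f\|_Q\le2\mu+|f(\omega)|\ll b\mu+b^2\gamma.
\]
As $b^2\gamma=o(1)$, the claim follows. In particular, $r\ge1$.

The middle cluster is very thin in the real coordinate. Indeed, for $y\in Y_0$, we have $|\phi(y-a)|/L\le4b/n^2\le b\gamma$, so $f(\pi(y-a))\le f(y-a)+b\gamma$. Hence
\[
\frac1{|Y_0|}\sum_{y\in Y_0}\frac{f(\pi(y)-\pi(a))_+}{2\mu}\ll b^2\gamma=o(\theta^{2r}).
\]
So Lemma~\ref{lem:cap} applies to the points $\pi(y)$ with $y\in Y_0$ and the body $2Q_0$ in $\ker\phi$. We obtain $Y^*\subseteq Y_0$ with $|Y^*|\gg\theta^{r-1}k/b$ and a body $Q_0'$ in $\ker\phi$ such that
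\[
\pi(Y^*-Y^*)\subseteq Q_0'\qquad\text{and}\qquad\vol(Q_0')\ll\theta^{r+1}\vol(Q_0).
\]

\medskip
\noindent\textbf{Step 3: A new pair.} By \eqref{eq:spread}, the image of $Y^*$ in $B$ has a spread subset $B'$ of size $k'\ge\theta^{r-1}k/b^2$. Its level $\ell'$ is greater than $\ell$, since it lies below a single vertex of level $\ell$. Let $W=4bN_{\ell'}$. The differences of the points of $Y^*$ corresponding to $B'$ lie in the body
\[
Q'=\{x\in Q:\pi(x)\in Q_0',\ |\phi(x)|\le W\}.
\]
Let $e'\ge1$ be the dimension of the span of the integer points of $Q'$. By Lemma~\ref{lem:lattice}(3), $B'$ lies in a bounded GAP $P'$ of dimension $e'$ and volume $O(\#Q')$. Thus
\begin{equation}\label{eq:newE}
E(B',P')\ll b^{D-\ell'}\,\#Q'/N_{\ell'}.
\end{equation}
We show that $\Phi(B',P')>\Phi$, which is the required contradiction.

\medskip
\noindent\textbf{Case 1: $e'=e$.} In the coordinates $(\pi,\phi)$, the body $Q'$ lies in $Q_0'\times[-W,W]$, while $Q$ contains a cone with base $Q_0$ and height $L$. Since $Q'$ is full, Lemma~\ref{lem:lattice}(1) gives
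\[
\#Q'\ll\theta^{r+1}\frac WL\,\#Q\ll\theta^{r+1}\,\frac{bN_{\ell'}}{N_\ell}\,\#Q.
\]
As $\ell'\ge\ell+1$, it follows from \eqref{eq:newE} that $E(B',P')\ll\theta^{r+1}E_1$. By Lemma~\ref{lem:F}(2), \eqref{eq:lifted} and \eqref{eq:gain},
\[
\Phi(B',P')\gg b^{-10}\theta^{(r-1)(\rho_r-\eps)-(r+1)}\Phi\gg n^{\eps^6-10\eps^7}\Phi.
\]

\medskip
\noindent\textbf{Case 2: $e'<e$.} Now $\#Q'$ may be much larger than $\vol(Q')$, and we bound it using the randomness of $X$. Choose a maximal collection $y_1,\dots,y_M$ of points of $\tilde P$ whose values under $\phi$ differ pairwise by more than $2W$. The sets $y_i+Q'$ are disjoint and lie in $O(1)Q$, so $M\,\#Q'\ll\#Q$ by Lemma~\ref{lem:lattice}(2). By maximality and Lemma~\ref{lem:host}(2),
\[
MW\gg|P_1+\{-W,\dots,0\}|\ge b^{\ell-\ell'-2}N_\ell.
\]
Combining these bounds gives $\#Q'\ll b^{\ell'-\ell+3}(N_{\ell'}/N_\ell)\,\#Q$, so $E(B',P')\ll b^3E_1$ by \eqref{eq:newE}. Since $e'-1\le r-1$, parts 1, 2 and 4 of Lemma~\ref{lem:F}, together with \eqref{eq:lifted} and \eqref{eq:gain}, yield
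\[
\Phi(B',P')\gg b^{-3}(k'/k)^5\,G_{r-1}(k)/E_1\gg b^{-13}\theta^{5r}n^{\eps^3/72}\Phi\gg n^{\eps^3/100-13\eps^7}\Phi.
\]
In both cases, $\Phi(B',P')>\Phi$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:arbitrary}]
The lower bounds follow from Proposition~\ref{prop:lower}, as explained after its proof. For the upper bounds, let $\tau\le1/5$ and let $A$ be a $t$-non-averaging subset of $X$. We may assume that $|A|>(2J)^D$, as $(2J)^D=n^{o(1)}$. By \eqref{eq:spread}, $A$ has a spread subset $B$ of size $|A|n^{-o(1)}$. If $B$ has level $\ell$, then it lies in an interval $P$ of at most $4bN_\ell$ integers, and $E(B,P)\le4b^{D-\ell+1}\le8n$. Proposition~\ref{prop:tree} gives $F_0(|B|)\le n^{1+3\eps}$. Since $\tau\le(1-2\tau)/3\le\alpha_*(\tau)$, we conclude from \eqref{eq:invert} that
\[
|A|\le n^{\alpha_*(\tau)+6\eps}.
\]
The set $X$ has at least $n$ elements and $\eps$ can be arbitrarily small, so $g_t(n)\le n^{\alpha_*(\tau)+o(1)}$. Taking $\tau=1/5$ gives $g(n)\le n^{1/5+o(1)}$.
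\end{proof}

\end{document}
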